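\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Random cluster dynamics is rapidly mixing for all $1\le q\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every graph with $n$ vertices and $m$ edges, at every edge probability and every $q\in[1,2]$, the Glauber dynamics of the random cluster model has conductance $\Theta(1/m)$, relaxation time $O(mn^{1/3})$ and mixing time $O(m\sqrt n\log^2 n)$. No polynomial bound was known for $1<q<2$, and none holds for $q>2$. At $q=2$ the best previous mixing time bound was $O(mn\log n)$. We also prove that the Swendsen--Wang algorithm for the Ising model has relaxation time $O(n^{1/3})$ on every graph.
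\end{abstract}

\maketitle

\section{Introduction}

The random cluster model of Fortuin and Kasteleyn~\cite{FK} is obtained from bond percolation on a graph by giving each connected component an extra weight~$q$. At $q=2$ it is equivalent to the ferromagnetic Ising model, and for every real $q>0$ its partition function is, up to a simple factor, an evaluation of the Tutte polynomial. The simplest way to sample from it is the Glauber dynamics, which updates one randomly chosen edge at a time. We study this chain on an arbitrary graph with $n$ vertices and $m$ edges.

For $q>2$ the chain can need superpolynomial time, already on the complete graph~\cite{BS}, and approximating the partition function is as hard as approximately counting independent sets in bipartite graphs~\cite{GoJ}. A fully polynomial randomised approximation scheme (FPRAS) is known at $q=2$, by Jerrum and Sinclair~\cite{JS}, and for $0<q\le1$, by Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}. Guo and Jerrum~\cite{GJ} proved that the Glauber dynamics at $q=2$ mixes in $O(n^4m^3)$ steps at any fixed edge probability. Feng, Guo and Zhang~\cite{FGZ} recently reduced this to $O(mn\log n)$. Both proofs pass through even subgraphs, which are special to $q=2$. Guo and Jerrum raised the question of rapid mixing for $1<q<2$, and it has remained open (see~\cite{Li} for a recent account).

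We answer this question and also improve the bound at $q=2$. For all $1\le q\le2$, and uniformly in the edge probability, the mixing time is $O(m\sqrt n\log^2n)$ (Theorem~\ref{thm:main}). The relaxation time is $O(mn^{1/3})$ (Theorem~\ref{thm:gap}). The conductance is of order $1/m$, which is the largest possible for a chain of this kind (Theorem~\ref{thm:iso}). It follows that the Tutte polynomial $T(G;x,y)$ has an FPRAS when $x,y>1$ and $1<(x-1)(y-1)<2$. This is the part of the quadrant $x,y>1$ that the results above leave unclassified.

The method also applies to the Swendsen--Wang algorithm~\cite{SW} for the Ising model. Strong bounds are known for this chain in the presence of an external field~\cite{FGW,CJMYZ}. At zero field, the best general bound on its relaxation time that we know of is $O(mn)$, from~\cite{FGZ} and Ullrich's comparison theorem~\cite{Ul}. We obtain relaxation time $O(n^{1/3})$ and mixing time $O(n^{4/3})$, on every graph and at every temperature. This falls short of the conjecture, usually attributed to Peres, that the mixing time is always $O(n^{1/4})$, the order attained on the critical complete graph~\cite{LNNP}. Likewise, for the Glauber dynamics the threshold $q=2$ and the conductance are sharp, but we do not claim that the exponents $1/3$ and $1/2$ are.

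Our proof reveals the cluster of a vertex in continuous time, which is a localisation scheme in the sense of Chen and Eldan~\cite{CE}. In place of Ising spins we use the colouring in which each cluster is red with probability $1/q$, as in~\cite{BGJ,CM}. Following the third cumulant of the colours along the exploration, we extend the Griffiths--Hurst--Sherman (GHS) inequality~\cite{GHS} to all $q\in[1,2]$. The threshold $q=2$ appears because a coin of bias $1/q$ has non-positive third central moment exactly when $q\le2$. We then postpone a small part of each step of the exploration. The GHS inequality says that the resulting log-likelihood ratio has non-positive third derivative, and this leads to an isoperimetric inequality with an absolute constant. Finally, monotonicity turns that inequality into a mixing time bound.

\section{The Random Cluster Model and Its Dynamics}\label{sec:model}

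Throughout, $G=(V,E)$ has $n\ge2$ vertices and $m\ge1$ edges, $0<p<1$ and $1\le q\le2$. Loops and parallel edges are allowed. We assume $m\le n^2$, only so that $\log m=O(\log n)$. We write $A\lesssim B$ for $A=O(B)$, and implied constants are absolute.

The random cluster measure on $\Omega=\{\omega:\omega\subseteq E\}$ is
\[
 \pi(\omega)=Z^{-1}p^{|\omega|}(1-p)^{m-|\omega|}q^{\kappa(\omega)},
\]
where $\kappa(\omega)$ counts the components, or \emph{clusters}, of $(V,\omega)$. Edges in $\omega$ are \emph{open}. We write $\pi[f]$ for expectation, $\omega^e=\omega\cup\{e\}$, and
\[
 D_ef(\omega)=f(\omega^e)-f(\omega).
\]
Note that $D_ef$ vanishes when $e$ is open. Let $w=p/(1-p)$. The conditional odds $\rho_e(\omega)=\pi(\omega^e)/\pi(\omega\setminus\{e\})$ equal $w$ if the ends of $e$ are connected in $\omega\setminus\{e\}$, and $w/q$ otherwise.

We use two standard facts~\cite[Chapters 2 and 3]{Gr}. Increasing functions are positively correlated under $\pi$, also when $p$ depends on the edge (the FKG inequality). A measure whose conditional odds are always at least $r$ stochastically dominates the product measure with odds $r$, and the reverse holds if they are always at most~$r$.

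The Glauber dynamics $P_{RC}$ picks $e\in E$ uniformly at random. If $e$ is closed, it is opened with probability $u(\rho_e)$. If it is open, it is closed with probability $u(1/\rho_e)=u(\rho_e)/\rho_e$. We allow both the lazy Metropolis rule $u(\rho)=\frac12\min\{1,\rho\}$ used in~\cite{GJ} and the heat-bath rule $u(\rho)=\rho/(1+\rho)$ used in~\cite{FGZ}. In either case $u$ is increasing, $\frac12\le u(\rho)+u(1/\rho)\le1$, and $u(\rho_e)\ge p/4$. So the probability that $e$ is open after its update increases with $\omega$ and with $\rho_e$. Using the same edge and the same uniform random number in all copies of the chain therefore gives a \emph{monotone coupling}. The Dirichlet form of $P_{RC}$ is
\begin{equation}\label{eq:dir}
 \frac1m\sum_e\pi\big[u(\rho_e)(D_ef)^2\big]\ \ge\ \frac p{4m}\sum_e\pi\big[(D_ef)^2\big].
\end{equation}

When $q=2$, the Swendsen--Wang chain $P_{SW}$ gives the clusters of $\omega$ independent uniform spins, producing $\sigma\in\{0,1\}^V$. It then forms a new $\omega$ by keeping each monochromatic edge independently with probability~$p$. In equilibrium $\sigma$ has the Ising distribution with edge weight $1/(1-p)$. The chains on $\omega$ and on $\sigma$ are positive semidefinite and have the same non-zero eigenvalues. The Dirichlet form of the former is $\E\Var(f\mid\sigma)$.

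The \emph{relaxation time} of a reversible chain is the largest ratio of $\Var f$ to the Dirichlet form of $f$. Its \emph{conductance} is the smallest ratio of the Dirichlet form of $1_A$ to $\pi(A)$, over sets with $0<\pi(A)\le\frac12$. Its \emph{mixing time} $\tau_\varepsilon$ is the number of steps needed to come within total variation distance $\varepsilon$ of equilibrium from every initial state.

\section{Exploring a Cluster}\label{sec:explore}

A \emph{state} is a vector $J\in[0,\infty]^E$, and $\pi_J$ is the random cluster measure with edge probabilities $p_e=1-\ee^{-J_e}$. Fix a \emph{root} $o\in V$. Given $\omega\sim\pi_J$, colour the cluster of $o$ red. Colour each other cluster independently, red with probability $1/q$ and blue otherwise. Let $S_i$ be the indicator that vertex $i$ is red. We write $\av{\cdot}_J$, $\Cov_J$ and $\Var_J$ for the joint law of $(\omega,S)$, and omit $J$ when it is the current state. We have
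\begin{equation}\label{eq:pos}
 \av{S_i}\ge\tfrac12,\qquad \Cov(S_i,S_j)\ge0 .
\end{equation}
The second inequality follows from FKG, since $\av{S_i\mid\omega}$ is increasing in $\omega$ and the covariance given $\omega$ is non-negative.

Let $C(J)$ be the set of vertices joined to $o$ by paths of edges with $J_e=\infty$. Consider an edge $e$ with one end in $C(J)$, and call its other end $i$; this may also lie in $C(J)$. The weight of a compatible pair $(\omega,S)$ is proportional to
\[
 (q-1)^{\#\{\text{blue clusters}\}}\prod_{e'\in\omega}p_{e'}\prod_{e'\notin\omega}(1-p_{e'}).
\]
Hence, given $S$ and the other edges, $e$ is open with probability $p_eS_i$. Moreover, up to normalisation, the law of $(\omega\setminus\{e\},S)$ depends on $J_e$ only through the factor $\exp(J_eS_i)$. Let $J^e$ be the state obtained by setting $J_e=\infty$; this opens $e$ and conditions on $S_i=1$. Put $\mu=\av{S_i}$. For $J_e<\infty$ and any function $X(\omega,S)$, this description gives
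\begin{equation}\label{eq:deriv}
 \frac{\partial\av X}{\partial J_e}=\Cov(X,S_i)+\av{S_iD_eX}=\mu\big(\av X_{J^e}-\av X_J\big).
\end{equation}

Call $e$ \emph{live} if it has an end in $C(J)$ and $0<J_e<\infty$. Fix an ordering of $E$. The \emph{plain exploration} takes the first live edge $e$ and lowers $J_e$ at unit speed, while a clock \emph{rings} at rate $\mu$. If the clock rings before $J_e$ reaches $0$, the state jumps to $J^e$. The exploration then moves to the next live edge, and it ends at a \emph{terminal} state $J_*$ with no live edges. The symbols $e$, $i$ and $\mu$ always refer to the edge being examined.

The \emph{drift} of a process $Y$ is $\D Y=\dot Y+\mu\,\Delta Y$, where $\dot Y$ is its derivative between rings and $\Delta Y$ is the jump that a ring would cause. Thus $Y-\int\D Y\,dt$ is a martingale. The duration and the number of rings are bounded, as are all the processes below, so optional stopping always applies. For a predictable process $y$ we write $\sum y$ for the sum of its values just before the rings, so that $\E\sum y=\E\int\mu y\,dt$.

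By~\eqref{eq:deriv}, $\av X_J$ is a martingale for every $X$. This remains true for more general explorations, which may put an edge aside and return to it later, and may multiply the speed and the ringing rate by a common predictable factor in $[\frac14,1]$. Such a factor only multiplies the drift of every function of the state.

The measure $\pi_{J_*}$ is the initial measure conditioned on the status of all edges touching the cluster of $o$. Different terminal states correspond to disjoint events. By the martingale property, \emph{the law of $J_*$ is therefore the same for all explorations}. In a terminal state $\av{S\mid\omega}$ is constant, so
\begin{equation}\label{eq:term}
 \Cov_{J_*}(f,S_j)=0\qquad\text{for every $j\in V$ and every function $f$ of $\omega$.}
\end{equation}

For $c\in\mathbb R^V$, let $N_J(c)=-\av{(c\cdot S-\av{c\cdot S}_J)^3}_J$.

\begin{lemma}\label{lem:ghs}
Let $c_0\in[0,\infty)^V$. Along the plain exploration from $J_0$, let $c$ evolve continuously from $c_0$ according to
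\[
 \dot c_i=x:=\Cov(S_i,c\cdot S)/\mu ,
\]
the other coordinates staying fixed. Let $c_*$ be its final value. Then $x\ge0$ and, for every $X(\omega,S)$,
\begin{align}
 N_{J_0}(c_0)&\ge2\,\E\sum x^3,\label{eq:cubic}\\
 \E\Var_{J_*}(c_*\cdot S)&=\Var_{J_0}(c_0\cdot S)+\E\sum x^2,\label{eq:square}\\
 \Cov_{J_0}(X,c_0\cdot S)&=\E\sum x\,\av{D_eX\mid S_i=1}+\E\Cov_{J_*}(X,c_*\cdot S).\label{eq:cov}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:pos}, $c$ and $x$ stay non-negative. We first compute drifts with $c$ held fixed. Let
\[
 \psi=\ln\av{\ee^{h\,c\cdot S}},\qquad 1+\xi=\frac{\av{S_i\ee^{h\,c\cdot S}}}{\mu\av{\ee^{h\,c\cdot S}}}.
\]
By~\eqref{eq:deriv}, $\dot\psi=-\mu\xi$ and $\Delta\psi=\ln(1+\xi)$. Hence $\D\psi=\mu(-\xi^2/2+\xi^3/3-\cdots)$. The expansions in $h$ are
\[
 \psi=h\av{c\cdot S}+\frac{h^2}2\Var(c\cdot S)-\frac{h^3}6N(c)+\cdots,\qquad
 \xi=hx-\frac{h^2}{6\mu}\frac{\partial N}{\partial c_i}+\cdots.
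\]
Comparing coefficients, $\Var(c\cdot S)$ has drift $-\mu x^2$ and $N(c)$ has drift $-x\,\partial N/\partial c_i-2\mu x^3$. Next, $\Cov(X,c\cdot S)$ is a martingale minus the product of the martingales $\av X$ and $\av{c\cdot S}$. Since $\Delta\av{c\cdot S}=x$, its drift is
\[
 -\mu x\,\Delta\av X=-x\Cov(X,S_i)-x\av{S_iD_eX}.
\]
The motion of $c$ adds $2\mu x^2$, $x\,\partial N/\partial c_i$ and $x\Cov(X,S_i)$ to these three drifts. So
\[
 \D\Var(c\cdot S)=\mu x^2,\qquad \D N(c)=-2\mu x^3,\qquad \D\Cov(X,c\cdot S)=-x\av{S_iD_eX}.
\]
This proves~\eqref{eq:square} and~\eqref{eq:cov}. For~\eqref{eq:cubic} it remains to show that $N_{J_*}(c_*)\ge0$. As $\av{S\mid\omega}$ is constant in a terminal state,
\[
 N_{J_*}(c_*)=\frac1q\Big(1-\frac1q\Big)\Big(\frac2q-1\Big)
 \Big\langle\sum_{H}\Big(\sum_{j\in H}c_{*,j}\Big)^3\Big\rangle_{J_*},
\]
where $H$ ranges over the clusters not containing $o$. This is non-negative because $1\le q\le2$.
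\end{proof}

The map $c_0\mapsto(x,c_*)$ is linear, so polarising this argument shows that every joint third cumulant of the $S_j$ is non-positive. At $q=2$ this is the GHS inequality, with $o$ as the ghost vertex.

\section{Postponing Part of the Exploration}\label{sec:skip}

Lemma~\ref{lem:ghs} controls covariances with linear functions of $S$. To control the variance of an arbitrary function $X$, we postpone a fraction of each edge. The fraction is chosen so that the unfinished exploration looks like a finished one that is biased against $X$. The postponed parts act on $S$ as a positive external field, and this field has to undo the bias.

Fix a state $J_0$, a root, and a function $X(\omega,S)$ with values in $[0,1]$. Let $(J_t)_{0\le t\le T}$ be the plain exploration and $\PP_0$ its law. Put $b=\av X_{J^e}-\av X_J$ and
\[
 v:=\Var\big(\av X_{J_*}\big)=\E_0\int_0^T\mu b^2\,dt .
\]
Replacing $X$ by $1-X$ affects none of our conclusions. So we may assume $\E_0\int_0^T\mu b_+^2\,dt\ge v/2$, where $b_+=\max\{b,0\}$. Let $s\in(0,\frac12]$ be an absolute constant, to be chosen later.

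Along each trajectory define continuous processes $z_t\in[0,\infty)^E$ and $c_t\in[0,\infty)^V$. They start from $0$, and only the current coordinates move, according to
\begin{equation}\label{eq:alpha}
 \dot z_e=\dot c_i=\alpha,\qquad (1-\alpha)\mu^1=(1-sb_+)\mu .
\end{equation}
Here, for $0\le\lambda\le1$, we set $J_t^\lambda=J_t+\lambda z_t$ and $\mu^\lambda=\av{S_i}_{J^\lambda_t}$. The law of $S$ in the state $J^\lambda_t$ is its law in $J_t$ tilted by $\exp(\lambda c_t\cdot S)$. So~\eqref{eq:alpha} is an ordinary differential equation between rings. By~\eqref{eq:pos} we have $\frac12\le\mu\le\mu^\lambda\le1$, and hence $0\le\alpha\le\frac34$.

Let $\PP_\lambda$ be the law of the trajectory $(J_t)$ when the ringing rate is changed from $\mu$ to $(1-\lambda\alpha)\mu^\lambda$. Under $\PP_\lambda$, the process $J^\lambda_t$ is an exploration from $J_0$ run at speed $1-\lambda\alpha$. Up to time $t$, the logarithm of the density $d\PP_\lambda/d\PP_0$ is
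\begin{equation}\label{eq:ell}
 \ell_t(\lambda)=\sum_{\text{rings in }[0,t]}\ln(1-\lambda\alpha)+\ln\av{\ee^{\lambda c_t\cdot S}}_{J_t}.
\end{equation}
Indeed, the right-hand side starts at $0$, has derivative $\mu-(1-\lambda\alpha)\mu^\lambda$ between rings, and jumps by $\ln((1-\lambda\alpha)\mu^\lambda/\mu)$ at a ring.

Let $\zeta$ be the first time at which $\max_\lambda|\ell_t(\lambda)|\ge1$, or $T$ if there is no such time. Write $\ell=\ell_\zeta$. The jumps have size at most $\ln4$, so
\begin{equation}\label{eq:bounded}
 |\ell(\lambda)|\le3\qquad(0\le\lambda\le1).
\end{equation}

We complete the exploration $(J^\lambda_t)_{t\le\zeta}$ by running the plain exploration from $J^\lambda_\zeta$. In this second phase $c$ evolves from $c_\zeta$ as in Lemma~\ref{lem:ghs}. We keep the notation $\E_\lambda$ for the completed process, and write $J_*$ and $c_*$ for its final values. Define
\[
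 y=\frac{\alpha}{1-\lambda\alpha}\quad\text{in the first phase},\qquad y=x\quad\text{in the second phase}.
\]
Finally, let $i(e)$ be the end of $e$ that played the role of $i$ in the first phase. By~\eqref{eq:deriv},
\begin{equation}\label{eq:M}
 M_\lambda:=\frac{d}{d\lambda}\av X_{J^\lambda_\zeta}
 =\Cov_{J^\lambda_\zeta}(X,c_\zeta\cdot S)+\sum_ez_{\zeta,e}\av{S_{i(e)}D_eX}_{J^\lambda_\zeta}.
\end{equation}
An edge whose clock has rung contributes to neither side.

\begin{lemma}\label{lem:key}
If $s$ is a small enough absolute constant, then
\[
 v\lesssim\int_0^1\E_\lambda|M_\lambda|\,d\lambda
 \qquad\text{and}\qquad
 \int_0^1\Big(\E_\lambda\sum y^3\Big)^{1/3}d\lambda\lesssim v^{1/3}.
\]
Consequently, if $\E_\lambda|M_\lambda|\le B\,(\E_\lambda\sum y^3)^{1/3}$ for all $\lambda$, then $v\lesssim B^{3/2}$.
\end{lemma}

\begin{proof}
Until $s$ is fixed, the implied constants do not depend on it. Differentiating~\eqref{eq:ell} gives
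\[
 -\ell'''(\lambda)=2\sum_{\text{first phase}}y^3+N_{J^\lambda_\zeta}(c_\zeta).
\]
By~\eqref{eq:cubic}, $\ell'''\le0$ on every trajectory, and
\begin{equation}\label{eq:ycube}
 2\,\E_\lambda\sum y^3\le\E_\lambda|\ell'''(\lambda)|.
\end{equation}

We have $\ell(0)=0$. The quadratic that agrees with $\ell$ at $0$, $\frac12$ and $1$ is
\[
 Q(\lambda)=4\lambda(1-\lambda)\ell(\tfrac12)+\lambda(2\lambda-1)\ell(1).
\]
The function $(\ell-Q)'$ is concave and, by Rolle's theorem, has two zeros in $(0,1)$. So it is non-positive at both endpoints. That is,
\[
 W_0:=4\ell(\tfrac12)-\ell(1)-\ell'(0)\ge0,\qquad
 W_1:=3\ell(1)-4\ell(\tfrac12)-\ell'(1)\ge0 .
\]
Let $W=W_0+W_1$. Concavity gives $(\ell-Q)'\ge-W$ on $[0,1]$. Since $\ell-Q$ vanishes at both endpoints, $|\ell-Q|\le W$. This and integration by parts give, respectively,
\begin{equation}\label{eq:W}
 \max_\lambda|\ell(\lambda)|\le|\ell(\tfrac12)|+|\ell(1)|+W,\qquad
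 W=\int_0^1\lambda(1-\lambda)|\ell'''(\lambda)|\,d\lambda .
\end{equation}

We now bound $\E_0W$. For every $\lambda$ we have $\E_0\ee^{\ell(\lambda)}=1$. Hence $\E_\lambda\ell'(\lambda)=0$ and, by~\eqref{eq:bounded},
\[
 \E_0\,\ell(\lambda)^2\lesssim\E_0\big[\ee^{\ell(\lambda)}-1-\ell(\lambda)\big]=-\E_0\,\ell(\lambda).
\]
Under $\PP_1$ the ringing rate is $(1-sb_+)\mu$. Therefore
\[
 \E_0W_0+4\big(-\E_0\,\ell(\tfrac12)\big)=-\E_0\,\ell(1)
 =\E_0\int_0^\zeta\mu\big(-\ln(1-sb_+)-sb_+\big)\,dt\le s^2v .
\]
Both terms on the left are non-negative. So $\E_0W_0\le s^2v$, and for $\lambda\in\{\frac12,1\}$ both $|\E_0\,\ell(\lambda)|$ and $\E_0\,\ell(\lambda)^2$ are $O(s^2v)$. For the same two values of $\lambda$, Cauchy--Schwarz and~\eqref{eq:bounded} give
\[
 |\E_1\ell(\lambda)|\le|\E_0\,\ell(\lambda)|+\E_0\big|(\ee^{\ell(1)}-1)\ell(\lambda)\big|\lesssim s^2v .
\]
As $\E_1\ell'(1)=0$, it follows that $\E_0W_1\le\ee^3\E_1W_1\lesssim s^2v$. Thus $\E_0W\lesssim s^2v$.

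Now~\eqref{eq:bounded}, \eqref{eq:ycube} and~\eqref{eq:W} show that $\int_0^1\lambda(1-\lambda)\,\E_\lambda\sum y^3\,d\lambda\lesssim v$. The second claim of the lemma follows from H\"older's inequality, because $(\lambda(1-\lambda))^{-1/2}$ is integrable.

For the first claim, \eqref{eq:W} and Markov's inequality give $\PP_0(\zeta<T)\lesssim s^2v$. Fix $s$ so that this probability is at most $v/4$. Given the past at time $\zeta$, the expectation of $\int_\zeta^T\mu b^2\,dt$ is the variance of a variable in $[0,1]$, so it is at most $1$. Hence $\E_0\int_0^\zeta\mu b_+^2\,dt\ge v/4$. Under $\PP_1$, the process $\av X_{J^1_t}$ is a martingale, whereas $\av X_{J_t}$ has drift $-s\mu b_+^2$. Therefore
\[
 \E_1\int_0^1M_\lambda\,d\lambda=\E_1\big[\av X_{J^1_\zeta}-\av X_{J_\zeta}\big]
 =s\,\E_1\int_0^\zeta\mu b_+^2\,dt\ge\frac{s\,v}{4\ee^3}.
\]
Finally, $\E_1|M_\lambda|\le\ee^6\E_\lambda|M_\lambda|$ by~\eqref{eq:bounded}.
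\end{proof}

We need one more consequence of~\eqref{eq:ell}. We have $\ell''(\lambda)=\Var_{J^\lambda_\zeta}(c_\zeta\cdot S)-\sum_{\text{first phase}}y^2$, and differentiating $\E_0\ee^{\ell}=1$ twice gives $\E_\lambda\ell''=-\E_\lambda(\ell')^2\le0$. Together with~\eqref{eq:square}, this yields
\begin{equation}\label{eq:varbound}
 \E_\lambda\Var_{J_*}(c_*\cdot S)\le\E_\lambda\sum y^2 .
\end{equation}

\section{Conductance and Relaxation Time}\label{sec:gap}

A \emph{complete exploration} proceeds in rounds. Each round takes as its root an end of an edge with $0<J_e<\infty$, and runs the plain exploration. The process stops when no such edge remains. The clusters found in different rounds are disjoint. For a function $f$ of $\omega$, the process $\pi_J[f]$ is a martingale throughout. So the variance of $f$ is the expected sum of the conditional variances of $\pi_{J_*}[f]$ over the rounds.

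\begin{theorem}\label{thm:iso}
For every $f:\Omega\to[0,1]$,
\[
 \Var_\pi f\lesssim p\sum_e\pi\big[|D_ef|^{3/2}\big].
\]
In particular, the conductance of $P_{RC}$ is $\Theta(1/m)$.
\end{theorem}

\begin{proof}
Define
\[
 \mathcal A(J)=2\sum_e(1-\ee^{-J_e/2})\,\pi_J\big[|D_ef|^{3/2}\big].
\]
Each $\pi_J[|D_ef|^{3/2}]$ is a martingale, and the one belonging to the current edge jumps to $0$ at a ring. Hence $\D\mathcal A=-\ee^{-J_e/2}\pi_J[|D_ef|^{3/2}]$. Let $a=\av{|D_ef|\mid S_i=1}$. Given $S_i=1$, the edge $e$ is closed with probability $\ee^{-J_e}$, and otherwise $D_ef=0$. So H\"older's inequality gives $\mu a^{3/2}\le-\D\mathcal A$. For any exploration of a single cluster from $J_0$, it follows that
\[
 \E\sum a^{3/2}\le\delta:=\mathcal A(J_0)-\E\mathcal A(J_*).
\]
The number $\delta$ does not depend on the exploration.

Apply Section~\ref{sec:skip} with $X=f$. By the martingale property,
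\[
 \E_\lambda\sum_ez_{\zeta,e}\av{S_{i(e)}|D_ef|}_{J^\lambda_\zeta}
 =\E_\lambda\int_0^\zeta\alpha\av{S_i|D_ef|}_{J^\lambda_t}\,dt
 =\E_\lambda\sum_{\text{first phase}}ya .
\]
By~\eqref{eq:cov} and~\eqref{eq:term}, the expected absolute value of the covariance in~\eqref{eq:M} is at most the corresponding sum over the second phase. Hence
\[
 \E_\lambda|M_\lambda|\le\E_\lambda\sum ya\le\delta^{2/3}\Big(\E_\lambda\sum y^3\Big)^{1/3},
\]
and Lemma~\ref{lem:key} gives $\Var(\pi_{J_*}[f])\lesssim\delta$. These bounds telescope over the rounds of a complete exploration. Since $1-\ee^{-J_e/2}\le p_e$, the inequality follows.

Taking $f=1_A$ and using~\eqref{eq:dir} gives the lower bound on the conductance. For the upper bound, take the less likely of the events $\{e\in\omega\}$ and $\{e\notin\omega\}$ for any one edge $e$.
\end{proof}

To pass to unbounded functions we use the usual dyadic truncation; see~\cite{BCLS}. Let $g\ge0$ satisfy $\pi(g>0)\le\frac12$. For $k\in\mathbb Z$ put $g_k=\min\{(2^{-k}g-1)_+,1\}$, and let $\Sigma=\sum_k4^k\pi(g\ge2^k)$. We have $\Var g_k\ge\frac12\pi[g_k^2]\ge\frac12\pi(g\ge2^{k+1})$. Therefore
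\begin{equation}\label{eq:trunc}
 \pi[g^2]\le3\Sigma,\qquad \sum_k4^k\Var g_k\ge\frac\Sigma8,\qquad \sum_k4^k\pi[g_k]\le\Sigma .
\end{equation}
Also, for all $\omega$ and $\omega'$,
\begin{equation}\label{eq:incr}
 \sum_k2^k|g_k(\omega)-g_k(\omega')|=|g(\omega)-g(\omega')|.
\end{equation}
Note that $D_eg_k(\omega)=0$ unless $2^k<\max\{g(\omega),g(\omega^e)\}$. Applying Theorem~\ref{thm:iso} to each $g_k$ and summing with weights $4^k$ therefore gives the following.

\begin{corollary}\label{cor:hom}
If $g\ge0$ and $\pi(g>0)\le\frac12$, then
\[
 \pi[g^2]\lesssim p\sum_e\pi\Big[\max\{g(\omega),g(\omega^e)\}^{1/2}\,|D_eg|^{3/2}\Big].
\]
\end{corollary}

\begin{theorem}\label{thm:gap}
The relaxation time of $P_{RC}$ is $O(mn^{1/3})$. For $q=2$, the relaxation time of $P_{SW}$ is $O(n^{1/3})$.
\end{theorem}

\begin{proof}
For a function $f$ of $\omega$, let $f_J=\av{f\mid S}_J$ and
\[
 \mathcal B_J(f)=\av{(f-f_J)^2}_J,\qquad \mathcal E_J(f)=\sum_ep_e\,\pi_J\big[(D_ef)^2\big].
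\]
Let $\mathcal F$ denote either $\mathcal E$ or, if $q=2$, $\mathcal B$. When $q=2$, symmetry between the colours shows that $\mathcal B$ does not depend on the root and is the Dirichlet form of $P_{SW}$. In view of~\eqref{eq:dir}, it suffices to prove that $\Var_\pi f\lesssim n^{1/3}\mathcal F(f)$.

For any fixed function $X$ of $S$, the process
\begin{equation}\label{eq:pyth}
 \av{(f-X)^2}_J=\mathcal B_J(f)+\av{(f_J-X)^2}_J
\end{equation}
is a martingale. Take $X$ to be the current $f_J$. The last term then has derivative $0$ and jump $\av{(f_{J^e}-f_J)^2}_{J^e}$. On $\{S_i=1\}$ we have $f_{J^e}-f_J=\av{D_ef\mid S}$, which determines $\D\mathcal B$. As in the proof of Theorem~\ref{thm:iso}, $\D\mathcal E=-\ee^{-J_e}\pi_J[(D_ef)^2]$. Using Cauchy--Schwarz twice, we obtain
\begin{equation}\label{eq:budget}
 \D\mathcal F\le\D\mathcal B=-\big\langle S_i\av{D_ef\mid S}^2\big\rangle\le-\mu\av{D_ef\mid S_i=1}^2 .
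\end{equation}

\emph{Step 1: bounded functions.} Let $0\le f\le1$, and consider one round starting from $J_0$. Apply Section~\ref{sec:skip} with $X=f_{J_0}$, a function of $S$ alone. By~\eqref{eq:pyth} and~\eqref{eq:budget},
\[
 \delta:=\E\av{(X-f_{J_*})^2}_{J_*}=\mathcal B_{J_0}(f)-\E\mathcal B_{J_*}(f)\le\mathcal F_{J_0}(f)-\E\mathcal F_{J_*}(f).
\]
Let $\nu=\E|C(J_*)|$. Neither $\delta$ nor $\nu$ depends on the exploration.

Since $D_eX=0$, equations~\eqref{eq:M} and~\eqref{eq:cov} show that $M_\lambda$ is the conditional expectation of $\Cov_{J_*}(X,c_*\cdot S)$ given the first phase. By~\eqref{eq:term} we may replace $X$ by $X-f_{J_*}$ in this covariance. So~\eqref{eq:varbound} and Cauchy--Schwarz give $\E_\lambda|M_\lambda|\le(\delta\,\E_\lambda\sum y^2)^{1/2}$.

If $i$ already belongs to $C(J)$, then $S_i\equiv1$, so $b$, $\alpha$ and $x$ all vanish. Every other ring enlarges $C(J)$. Thus at most $|C(J_*)|$ rings have $y\ne0$, and H\"older's inequality gives
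\[
 \E_\lambda|M_\lambda|\le\delta^{1/2}\nu^{1/6}\Big(\E_\lambda\sum y^3\Big)^{1/3}.
\]
By Lemma~\ref{lem:key}, $v\lesssim\delta^{3/4}\nu^{1/4}$. Since $\delta\le1\le\nu$, we get $\Var(\pi_{J_*}[f])\le2v+2\delta\lesssim\delta^{3/4}\nu^{1/4}$. Sum this over the rounds of a complete exploration, using H\"older's inequality and the disjointness of the clusters. For every state $J$ we obtain $\Var_Jf\lesssim\mathcal F_J(f)^{3/4}n^{1/4}$. With $\eta=1/80$, Young's inequality gives
\begin{equation}\label{eq:weak}
 \Var_Jf\le\eta^2+O(n^{1/3})\,\mathcal F_J(f).
\end{equation}

\emph{Step 2: functions with small mean.} We claim that, for $0\le f\le1$,
\begin{equation}\label{eq:small}
 \Var_\pi f\le5\eta\,\pi[f]+O(n^{1/3})\,\mathcal F(f).
\end{equation}
If $\pi[f]\ge\eta$, this follows from~\eqref{eq:weak}. Otherwise, run a complete exploration until it ends or $\pi_J[f]\ge\eta$. Let $J$ be the state reached and $F=\pi_J[f]$, so that $\pi[f^2]=\E F^2+\E\Var_Jf$.

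The variance $\Var_Jf$ vanishes unless $F\ge\eta$, an event of probability at most $\pi[f]/\eta$. As $\mathcal F$ is a supermartingale, \eqref{eq:weak} gives $\E\Var_Jf\le\eta\,\pi[f]+O(n^{1/3})\mathcal F(f)$.

If $F>4\eta$, then we stopped at a ring. In terms of the state just before that ring,
\[
 F=\av{f\mid S_i=1}+a\le2\eta+a,\qquad\text{where } a=\av{D_ef\mid S_i=1},
\]
because $\mu\ge\frac12$. So $F\le2a$ in this case. By~\eqref{eq:budget},
\[
 \E F^2\le4\eta\,\pi[f]+4\,\E\sum a^2\le4\eta\,\pi[f]+4\mathcal F(f).
\]
This proves~\eqref{eq:small}.

\emph{Step 3: all functions.} The form $\mathcal F(f)$ is a non-negative combination of the squares $(f(\omega)-f(\omega'))^2$. Let $g\ge0$ with $\pi(g>0)\le\frac12$. Then $\sum_k4^k\mathcal F(g_k)\le\mathcal F(g)$ by~\eqref{eq:incr}. Applying~\eqref{eq:small} to each $g_k$ and using~\eqref{eq:trunc} gives $\Sigma/8\le\Sigma/16+O(n^{1/3})\mathcal F(g)$. Hence $\pi[g^2]\lesssim n^{1/3}\mathcal F(g)$. For general $f$, subtract a median and apply this to the positive and negative parts, whose forms sum to at most $\mathcal F(f)$.
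\end{proof}

\section{Mixing Time}\label{sec:mix}

The usual passage from relaxation time to mixing time loses a factor $\ln(1/\min_\omega\pi(\omega))$, which is at least of order $m$. We avoid this by following the chain through a sequence of tilted measures. It is convenient to work in continuous time, with generator $\mathcal L=m(P_{RC}-I)$, so that each edge is updated at rate~$1$.

Let $\pi_\theta(\omega)\propto\ee^{\theta|\omega|}\pi(\omega)$. This is the random cluster measure with $w$ replaced by $\ee^\theta w$, and its edge probability is at most $\ee^{|\theta|}p$. Fix an increasing $f:\Omega\to[0,1]$, and let $f_t=\ee^{t\mathcal L}f$. By the monotone coupling, $f_t$ is also increasing.

\begin{lemma}\label{lem:decay}
There is an absolute constant $\gamma_0>0$ with the following property. Let $0<\theta\le1$ and $a\in\mathbb R$. Whenever $\pi_\theta(f_t>a)\le\frac12$,
\[
 \frac d{dt}\pi_\theta\big[(f_t-a)_+^2\big]\le-\gamma_0\sqrt\theta\;\pi_\theta\big[(f_t-a)_+^2\big].
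\]
The same holds for $\pi_{-\theta}[(a-f_t)_+^2]$ whenever $\pi_{-\theta}(f_t<a)\le\frac12$.
\end{lemma}

\begin{proof}
Let $g=(f_t-a)_+$. Where $g>0$ we have $\mathcal Lf_t\le\mathcal Lg$, so the derivative is at most $2\pi_\theta[g\mathcal Lg]$. Pairing $\omega$ with $\omega^e$ gives
\[
 -\pi_\theta[g\mathcal Lg]=\sum_e\pi_\theta\Big[u(\rho_e)\big((D_eg)^2+(\ee^\theta-1)\,g(\omega^e)D_eg\big)\Big].
\]
Here $D_eg\ge0$. By the inequality of arithmetic and geometric means, the right-hand side is at least
\[
 \tfrac12\sqrt\theta\,p\sum_e\pi_\theta\big[g(\omega^e)^{1/2}(D_eg)^{3/2}\big].
\]
Now apply Corollary~\ref{cor:hom} to $\pi_\theta$. For the decreasing function $g=(a-f_t)_+$, the pairing gives
\[
 -\pi_{-\theta}[g\mathcal Lg]=\ee^{-\theta}\sum_e\pi_{-\theta}\Big[u(\rho_e)\big((D_eg)^2+(\ee^\theta-1)\,g(\omega)|D_eg|\big)\Big],
\]
and we conclude in the same way.
\end{proof}

\begin{lemma}\label{lem:couple}
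Under the monotone coupling in continuous time, the chains started from $E$ and from $\emptyset$ meet within time $O(\sqrt n\log^2n+mp/\sqrt n)$ with probability at least $0.95$.
\end{lemma}

\begin{proof}
Let $K=\lceil\sqrt n\rceil$ and $\eta=(5n)^{-3}$. Put $\theta_j=(j/K)^2$ and $a_j=\pi[f]+j\eta$. Define
\[
 \Xi_j=\ln\pi_{\theta_j}\big[(\pi_{\theta_{j+1}}/\pi_{\theta_j})^2\big],\qquad
 t_0=0,\qquad t_{j+1}=t_j+\frac{K}{\gamma(j+1)}\big(\Xi_j+4\ln\eta^{-1}\big),
\]
where $\gamma\le\gamma_0/2$ is a small absolute constant. We show by induction that, for $0\le j\le K$,
\begin{equation}\label{eq:ind}
 \pi_{\theta_j}\big[(f_t-a_j)_+^2\big]\le\exp\big(-\gamma(j+1)(t-t_j)/K\big)\qquad(t\ge t_j).
\end{equation}
The case $j=0$ follows from Theorem~\ref{thm:gap}, since $n^{1/3}\le K$. Suppose that~\eqref{eq:ind} holds for some $j<K$. For all $t\ge t_{j+1}$, the inequalities of Cauchy--Schwarz and Markov give
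\begin{equation}\label{eq:tail}
 \pi_{\theta_{j+1}}(f_t>a_{j+1})^2\le\ee^{\Xi_j}\pi_{\theta_j}(f_t>a_j+\eta)
 \le\ee^{\Xi_j}\eta^{-2}\pi_{\theta_j}\big[(f_t-a_j)_+^2\big]\le\eta^2 .
\end{equation}
So Lemma~\ref{lem:decay} applies at $\theta_{j+1}$ from time $t_{j+1}$ onwards, and yields~\eqref{eq:ind} for $j+1$.

To bound $t_K$, let $\Lambda(\theta)=\ln\pi[\ee^{\theta|\omega|}]$. This function is convex, and $0\le\Lambda'(\theta)=\pi_\theta[|\omega|]\le\ee^{|\theta|}mp$. With $h=\theta_{j+1}-\theta_j=(2j+1)/K^2$,
\[
 \Xi_j=\Lambda(\theta_j+2h)-2\Lambda(\theta_j+h)+\Lambda(\theta_j)
 \le\frac{2j+1}{K^2}\big(\Lambda'(\theta_{j+2})-\Lambda'(\theta_j)\big).
\]
The resulting sum telescopes, and $\theta_{K+1}\le4$. Hence $t_K\lesssim mp/K+K\log^2n$. Since $\theta_K=1$, \eqref{eq:tail} gives $\pi_1[f_{t_K}]\le\pi[f]+(K+1)\eta$.

The chain from $E$ is dominated by the chain in which every $\rho_e$ is replaced by $w$. In the latter, the edges are independent and each relaxes at rate at least $\frac12$. At time $t'=2\ln(m/\eta)$ its law is thus within $\eta$ of the product measure with odds $w$. That measure is dominated by $\pi_1$, whose conditional odds are at least $\ee w/q\ge w$. Therefore
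\[
 \max_\omega f_t(\omega)\le\pi[f]+(K+2)\eta\qquad(t\ge t'+t_K).
\]
The mirror argument uses $\pi_{-\theta_j}$, the levels $\pi[f]-j\eta$, the second part of Lemma~\ref{lem:decay}, and the product measure with odds $w/q$, which dominates $\pi_{-1}$. It gives $\min_\omega f_t(\omega)\ge\pi[f]-(K+2)\eta$ after a time obeying the same bound. Neither time depends on $f$.

Now let $f$ be the indicator that a given edge is open, and sum over the edges. The two coupled chains differ with probability at most $2m(K+2)\eta\le6n^3\eta<0.05$.
\end{proof}

The term $mp/\sqrt n$ matters only for dense graphs. In Appendix~\ref{sec:dense} we remove it, and show that on every graph the two chains meet within time $t=O(\sqrt n\log^2n)$ with probability at least $0.85$. By Markov's inequality, more than $10mt$ updates occur in this time with probability at most $0.1$. So all copies of the discrete chain coalesce within $10mt$ steps with probability at least $3/4$. Repeating this proves our main result.

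\begin{theorem}\label{thm:main}
For every graph, all $0<p<1$, all $1\le q\le2$ and all $0<\varepsilon\le\frac12$,
\[
 \tau_\varepsilon(P_{RC})=O\big(m\sqrt n\,\log^2n\,\log\varepsilon^{-1}\big),
\]
where the implied constant is absolute.
\end{theorem}

\begin{corollary}\label{cor:tutte}
For rational $x,y>1$ with $1\le(x-1)(y-1)\le2$, there is an FPRAS for $T(G;x,y)$.
\end{corollary}

\begin{proof}
Up to an explicit factor, $T(G;x,y)$ equals $Z$ with $q=(x-1)(y-1)$ and $p=1-1/y$. Raise the edge probabilities to $1$ one at a time, ending with the partition function $q^{\kappa(E)}$. Raising $p_e$ multiplies the partition function by the mean of $q^{\kappa(\omega^e)-\kappa(\omega)}\in[\frac12,1]$ under the current measure. That measure is a random cluster measure on a contraction of $G$. By Theorem~\ref{thm:main}, each of the $m$ ratios can be estimated to relative error $\varepsilon/(2m)$, with failure probability $1/(4m)$, in time polynomial in $n$ and $1/\varepsilon$.
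\end{proof}

\begin{corollary}\label{cor:sw}
For $q=2$ and $0<\varepsilon\le\frac12$, we have $\tau_\varepsilon(P_{SW})=O(n^{4/3}\log\varepsilon^{-1})$ on every graph and at every temperature.
\end{corollary}

This follows from Theorem~\ref{thm:gap} and a short burn-in argument, given in Appendix~\ref{sec:burn}.

\appendix

\section{Dense graphs}\label{sec:dense}

We contract highly connected subgraphs. The decomposition comes from Bencz\'ur and Karger~\cite{BK}, and Feng, Guo and Zhang~\cite{FGZ} used it to sparsify Ising models. Here it serves only in the analysis of the chain. We need Karger's bound~\cite{Ka}: a graph on at most $n$ vertices in which every cut has at least $k\ge1$ edges has at most $n^{2j}$ cuts with at most $jk$ edges, for each $j\ge1$.

Let $k=\lceil B p^{-1}\ln n\rceil$, where $B\ge12$ is a large constant. Starting from the single part $V$, split a part in two whenever its induced subgraph has a cut with fewer than $k$ edges. At the end, each part is a single vertex or induces a $k$-edge-connected subgraph. Fewer than $kn$ edges join different parts. Let $G'$ be obtained by contracting each part, keeping its internal edges as loops.

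Couple the two extremal chains with the chain $\underline\omega_t$ that starts from $\emptyset$ and has every $\rho_e$ replaced by $w/q$. Both contain $\underline\omega_t$ at all times. For $t\ge2$, the edges of $\underline\omega_t$ are independently open with probability at least $(1-\ee^{-1})p/2\ge p/4$. So, for a fixed edge $e$, a given part is disconnected in $\underline\omega_t\setminus\{e\}$ with probability at most
\[
 \sum_{j\ge1}n^{2(j+1)}(1-p/4)^{jk-1}\le4n^{4-B/4}.
\]
Call an update of $e$ \emph{bad} if, just before it, some part is disconnected in $\underline\omega\setminus\{e\}$. The expected number of bad updates during $[2,2+t]$ is at most $4tn^{7-B/4}$. At any other update, $\rho_e$ has the same value in $G$ and in $G'$. If there is no bad update, the two chains therefore move during this interval exactly as coupled chains on $G'$.

On $G'$ the loops evolve independently of the other edges. Each update of a loop makes all copies agree on it with probability at least $\frac12$. So all loops coalesce within time $O(\log n)$ with probability at least $0.95$. The number $m'$ of other edges satisfies $m'p\le n(B\ln n+1)$. By Lemma~\ref{lem:couple}, applied after padding with isolated vertices, they coalesce within time $t=O(B\sqrt n\log^2n)$ with probability at least $0.95$. For a large enough absolute constant $B$, we have $4tn^{7-B/4}\le0.05$ for all $n\ge2$. Hence the two chains on $G$ meet within time $O(\sqrt n\log^2n)$ with probability at least $0.85$.

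\section{Burn-in for the Swendsen--Wang algorithm}\label{sec:burn}

\begin{proof}[Proof of Corollary~\ref{cor:sw}]
It suffices to treat the chain on spins, since the chain on edges mixes at most one step later. Let $L=-\ln(1-p)$, and let $U(\sigma)$ be $L$ times the number of bichromatic edges. The stationary probability of $\sigma$ is at least $2^{-n}\ee^{-U(\sigma)}$. We claim that, from any start, $U\le16n$ after $O(\log n)$ steps with probability at least $7/8$.

Suppose first that $1-p<1/(16m)$. A given edge is bichromatic after $t$ steps with probability at most $2^{-t}+1-p$. So $U=0$ after $\lceil\log_2(16m)\rceil$ steps with probability at least $7/8$.

Otherwise $L\le\ln(16m)$. We use a form of the sampling lemma of~\cite{KKT}. In percolation with parameter $1-\ee^{-r}$ on any graph with $n$ vertices, let $d(r)$ be the expected number of edges joining different clusters. This is non-increasing in $r$, and it is minus the derivative of the expected number of clusters. Hence $L\,d(L)\le n$. Applying this to the graph of monochromatic edges gives
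\[
 \E[U(\sigma_{t+1})\mid\sigma_t]\le\tfrac12\big(U(\sigma_t)+n\big).
\]
As $U\le m\ln(16m)$, we have $\E U(\sigma_t)\le2n$ after $O(\log n)$ steps. The claim follows from Markov's inequality.

A configuration with $U\le16n$ has stationary probability $\ee^{-O(n)}$. By Theorem~\ref{thm:gap} and the standard spectral bound, a further $O(n^{1/3}\cdot n)$ steps bring the chain within distance $1/8$ of equilibrium. Thus $\tau_{1/4}(P_{SW})=O(n^{4/3})$, and the bound for general $\varepsilon$ follows by submultiplicativity.
\end{proof}

\end{document}
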